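\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}

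\begin{document}

\title{Optimal global gauges for connections with large curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connection with compact structure group $\G$, on a ball in $\R^d$ or on $\R^d$ with $d\ge 3$, has a global gauge in which $\nrm{A}_{L^{d,\infty}}\le C\nrm{F}_{L^{d/2}}$. The curvature need not be small, it may concentrate at any scale, and the gauge has no singularities. The weak norm can be replaced by $L^d$ if and only if $\pi_{d-1}(\G)=0$, which is always the case for $d=3$.

We also determine, up to a constant factor, the best bound in the good global gauge theorem of Oh and Tataru on a ball, as a function of the curvature norm and the concentration scale. As an application, smooth solutions of the energy critical hyperbolic Yang--Mills equation with semisimple structure group, in any topological class, are bounded in weak critical norms by their energy alone in a suitable spacetime gauge.
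\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns connections whose curvature is large in the scale-invariant space $L^{d/2}$. The base $X$ is a ball $B_R\subset\R^d$ or all of $\R^d$, with $d\ge3$, and the structure group $\G$ is compact. We ask how small the gauge potential can be made by a global gauge transformation.

In their study of the hyperbolic Yang--Mills equation in an arbitrary topological class, Oh and Tataru \cite{OT} bounded the potential by an unspecified function of the scales at which the curvature concentrates. We improve their good global gauge theorems in three directions.
\begin{enumerate}
\item \emph{Bounds by the curvature alone.} We remove the hypothesis on concentration, and obtain an estimate which is linear in the curvature (Theorems~\ref{thm:main} and \ref{thm:sub}).
\item \emph{The optimal dependence on the concentration scale.} In the norm used in \cite{OT}, we give explicit upper bounds (Theorems~\ref{thm:ball} and \ref{thm:whole}) and matching lower bounds on the ball (Theorem~\ref{thm:sharp}).
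\item \emph{Spacetime gauges.} We bound solutions of the hyperbolic Yang--Mills equation on $\R^{1+4}$ by their conserved energy (Theorem~\ref{thm:hyp}).
\end{enumerate}

\subsection{Rough connections and good global gauges}

Let $\G$ be a compact group of orthogonal $N\times N$ matrices, with Lie algebra $\g\neq0$. We use the framework of \cite{OT}. A \emph{connection} on $X$ is a $\g$-valued $1$-form $A\in W^{1,d/2}_{loc}(X)$, with curvature $F=\ud A+\frac12[A\wedge A]$. Connections given by local data always have such a representative \cite[Proposition~3.10]{OT}. A \emph{gauge transformation} is an element of the group $\cG^{2,d/2}_{loc}(X)$ of $\G$-valued maps in $W^{2,d/2}_{loc}(X)$. It acts by
\[
A^O=OAO^{-1}-O_{;x},\qquad O_{;x}=\rd O\,O^{-1}.
\]
We write $\tA$ for a gauge transform of $A$, and set
\[
M=\nrm{F}_{L^{d/2}(X)},\qquad \nrm{A}_{\dot W^{1,d/2}(X)}=\nrm{\rd A}_{L^{d/2}(X)}+\nrm{A}_{L^d(X)}.
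\]
For a fixed, sufficiently small $\eps_*>0$, the \emph{concentration scale} of $A$ is
\[
r_c=\sup\{r>0:\nrm{F}_{L^{d/2}(B_r(x)\cap X)}\le\eps_*\text{ for all }x\in X\}.
\]

If $M$ is small, Uhlenbeck's lemma \cite{U} gives $\nrm{\tA}_{\dot W^{1,d/2}}\lesssim M$. For any finite $M$, \cite[Theorem~1.4]{OT} gives a gauge on $B_R$ with
\begin{equation}\label{eq:OT}
\nrm{\tA}_{\dot W^{1,d/2}(B_R)}\le C(\eps_*,R/r)\qquad\text{whenever } r_c\ge r.
\end{equation}
The analogue on $\R^d$ is \cite[Theorem~1.5]{OT}. There the potential is bounded after subtracting a term built from a $0$-homogeneous map $O_{(\infty)}$ into $\G$. The homotopy class of this map does not depend on the choices made \cite[Proposition~1.6]{OT}, and is called the \emph{topological class} of $A$.

\subsection{Bounds in terms of the curvature alone}

Throughout the paper,
\[
\gamma=\begin{cases}4/3&\text{if $d\ge4$ and $\g$ is not abelian},\\ 1&\text{otherwise}.\end{cases}
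\]
Our main result is a version of Uhlenbeck's estimate with no smallness hypothesis.

\begin{theorem}[Linear estimate]\label{thm:main}
Let $A$ be a connection on $X=B_R$ or $\R^d$ with $M<\infty$. There is a global gauge in which
\begin{equation}\label{eq:main}
\nrm{\tA}_{L^{d,\infty}(X)}\lesssim M,\qquad \nrm{\rd\tA}_{L^{d/2,\infty}(X)}\lesssim M+M^{\gamma},
\end{equation}
and also $\nrm{\tA}_{L^{d,\infty}(X)}\lesssim M^{\gamma/2}$ if $\g$ is semisimple. The constants depend only on $d$ and $\G$.

If $\pi_{d-1}(\G)=0$, then the same holds with $L^d$ and $L^{d/2}$ in place of $L^{d,\infty}$ and $L^{d/2,\infty}$.
\end{theorem}

Since $\pi_2(\G)=0$ for every compact Lie group, in three dimensions we get
\[
\nrm{\tA}_{\dot W^{1,3/2}(X)}\lesssim\nrm{F}_{L^{3/2}(X)}
\]
for every connection. Above the critical exponent, the strong estimate holds for all $d$ and $\G$.

\begin{theorem}[Nonabelian Sobolev inequality]\label{thm:sub}
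Let $\frac d2<p<d$ and $\frac1{p^*}=\frac1p-\frac1d$. Every connection with $F\in L^p(X)$ has a global gauge in which
\[
\nrm{\tA}_{L^{p^*}(X)}\lesssim_p\nrm{F}_{L^p(X)}.
\]
If $\gamma=1$, then also $\nrm{\rd\tA}_{L^p(X)}\lesssim_p\nrm{F}_{L^p(X)}$.
\end{theorem}

In particular, every finite energy connection on $\R^3$ has a gauge with $\nrm{\tA}_{\dot H^1}\lesssim\nrm{F}_{L^2}$.

\begin{remark}
The closest earlier result is due to Petrache and Rivi\`ere \cite{PR}, who identified $L^{4,\infty}$ as the right space in four dimensions. For $SU(2)$-bundles over a $4$-manifold they found a gauge, possibly singular, with $\nrm{\tA}_{L^{4,\infty}}\le f(M)$. The function $f$ comes from an induction on the energy. In the same setting, Wang \cite{W} found a Coulomb gauge with finitely many singularities, bounded by a non-explicit function of $M$ in a related weak space.

Theorem~\ref{thm:main} is restricted to Euclidean domains. On these, it covers all dimensions and groups, introduces no singularities, controls $\rd\tA$, and has the optimal growth in $M$. Like the gauges in \cite{OT,PR}, ours are not Coulomb gauges, and we do not know whether the Coulomb condition can be added.
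\end{remark}

\subsection{The optimal form of the good global gauge theorems}

For $M>0$ and $\Lambda\ge1$, let $L=\log(2+\Lambda M^{-1/2})$ and
\[
\Phi(M,\Lambda)=M+M^\gamma+
\begin{cases}
0&\text{if }\pi_{d-1}(\G)=0,\\
M\,L^{2/d}&\text{if $\pi_{d-1}(\G)$ is finite and nonzero},\\
M^{\frac d{d-1}}L^{2/d}&\text{if $\pi_{d-1}(\G)$ is infinite}.
\end{cases}
\]

\begin{theorem}[The ball]\label{thm:ball}
Let $A$ be a connection on $B_R$ with $r_c\ge r$, where $0<r\le R$. There is a global gauge in which
\[
\nrm{\tA}_{\dot W^{1,d/2}(B_R)}\lesssim\Phi(M,R/r)\lesssim(R/r)^{2\gamma}.
\]
\end{theorem}

Fix a smooth function $\chi$ which vanishes near $0$ and equals $1$ outside a compact set.

\begin{theorem}[The whole space]\label{thm:whole}
Let $A$ be a connection on $\R^d$ with $r_c\ge r$ and $\nrm{F}_{L^{d/2}(\R^d\setminus B_R)}\le\eps_*$, where $0<r\le R$. There is a global gauge in which $\tA=-\chi(\cdot/R)O_{(\infty);x}+\hat A$, where $O_{(\infty)}$ is smooth and $0$-homogeneous, and
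\[
\nrm{\hat A}_{\dot W^{1,d/2}(\R^d)}\lesssim\Phi(M,R/r),\qquad
\nrm{O_{(\infty)}}_{C^l(\mathbb S^{d-1})}\lesssim_l(1+M)^{\gamma l/2}\quad(l\ge0).
\]
If the topological class of $A$ is trivial, then we may take $O_{(\infty)}=Id$.
\end{theorem}

The bound on $O_{(\infty)}$ no longer involves $R/r$. The last assertion supplies the quantitative bound in the trivial class which was left aside in \cite[Remark~1.12]{OT}. We do not address the additional statements on higher regularity in \cite[Theorems~1.4 and 1.5]{OT}.

\begin{theorem}[Optimality]\label{thm:sharp}
There is a constant $C$ such that the following statements hold on $B_1$.
\begin{enumerate}
\item If $C\le M\le\Lambda^2/C$, there is a smooth connection with $\nrm{F}_{L^{d/2}}\le M$ and $r_c\ge1/\Lambda$ such that $\nrm{\tA}_{\dot W^{1,d/2}}\gtrsim\Phi(M,\Lambda)$ in every gauge.
\item If $M\ge C$, there is a smooth connection with $|F|\le M$ such that $\nrm{\tA}_{L^{d,\infty}}\gtrsim M^{\gamma/2}$ and $\nrm{\rd\tA}_{L^{d/2,\infty}}\gtrsim M^\gamma$ in every gauge. If $\g$ is not semisimple, there is also one with $\nrm{\tA}_{L^{d,\infty}}\gtrsim M$ in every gauge.
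\item If $\pi_{d-1}(\G)\ne0$, then $\inf_O\nrm{A^O}_{L^d}$ is not bounded by any function of $\nrm{F}_{L^{d/2}}$.
\end{enumerate}
\end{theorem}

Thus the best constant in \eqref{eq:OT} grows like $(R/r)^{8/3}$ if $d\ge4$ and $\g$ is not abelian, and like $(R/r)^2$ otherwise. Part (2) also shows that the gradient bound in Theorem~\ref{thm:sub} fails when $\gamma\ne1$.

\subsection{The hyperbolic Yang--Mills equation}

The equation $\mathbf D^\mu F_{\mu\nu}=0$ on Minkowski space $\R^{1+4}$ conserves the energy $\cE=\int_{\R^4}\sum_{\mu<\nu}|F_{\mu\nu}|^2\,\ud x$. The bound in a global spacetime gauge in \cite[Theorem~1.25]{OT} uses stronger norms than the one below. However, it depends on the concentration scale, and holds only for a time comparable to that scale.

\begin{theorem}\label{thm:hyp}
Let $\g$ be semisimple. Let $A$ be a smooth solution of the hyperbolic Yang--Mills equation on $I\times\R^4$ with finite energy $\cE$, where $I$ is an open interval. For each compact interval $J\subset I$ there is a smooth gauge on $J\times\R^4$ in which
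\[
\sup_{t\in J}\Big(\nrm{\tA_{t,x}(t)}_{L^{4,\infty}}^2+\nrm{\rd_{t,x}\tA_x(t)}_{L^{2,\infty}}+\nrm{\rd_x\tA_0(t)}_{L^{2,\infty}}\Big)\le C(\G)\,(1+\cE)^{2/3}.
\]
\end{theorem}

The bound is uniform as $J$ approaches a blow-up time or becomes infinitely long.

\subsection{Method and structure of the paper}

As in \cite{OT}, we start from Uhlenbeck's local gauges. Instead of patching them one at a time, we assemble them into a classifying map, in the manner of Narasimhan and Ramanan \cite{NR}. A global gauge is then a lift of this map. We show that the size of the best lift is governed by primitives of the Chern--Weil forms of $A$, which we estimate by Riesz potentials. The exponent $\frac23=\frac\gamma2$ comes from the cubic term of the Chern--Simons $3$-form.

The lift is built in Section~\ref{sec:lift} by rounding real cochains to integral ones. This idea comes from the work of Chambers, Dotterrer, Manin and Weinberger \cite{CDMW}, in the form given to it by Guth \cite{Gu} and Manin \cite{Ma}. Extensions to sections of fibrations and to variable meshes are anticipated in the introduction of \cite{Ma}.

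Section~\ref{sec:patch} turns the lift into a gauge. Sections~\ref{sec:bounds} and \ref{sec:neck} prove Theorems~\ref{thm:main}, \ref{thm:sub}, \ref{thm:ball} and \ref{thm:whole}. The second of these sections uses a decomposition into bubbles and necks, as does \cite{W}; here its cost must be linear in $M^{d/2}$. Theorems~\ref{thm:hyp} and \ref{thm:sharp} are proved in Sections~\ref{sec:hyp} and \ref{sec:lower}.

\section{Notation and conventions}\label{sec:not}

\begin{itemize}
\item Small constants $\eta$ and $\eps$ will be fixed depending only on $d$ and $\G$, and on $p$ in Theorem~\ref{thm:sub}. We assume $\eps_*\ll\eps$. Implicit constants may depend on these parameters, except that $\cO(a)$ denotes a quantity bounded by $Ca$ with $C$ independent of $\eta$ and $\eps$.

\item Matrices carry the Hilbert--Schmidt norm. We write $\Pi$ for the nearest point projection onto $\G$, defined on a small tubular neighborhood. It satisfies $\Pi(gZg')=g\Pi(Z)g'$ for $g,g'\in\G$. The class $W^{2,d/2}_{loc}\cap L^\infty$ is preserved by products and by composition with smooth maps.

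\item \emph{Uhlenbeck's lemma} (\cite{U}; see \cite[Theorem~3.11]{OT}). If $A\in W^{1,d/2}(B)$ on a ball $B$ and $\nrm{F}_{L^{d/2}(B)}$ is small, there is $O\in\cG^{2,d/2}(B)$ such that $A^O$ is divergence free, has zero normal component on $\rd B$, and obeys $\nrm{A^O}_{\dot W^{1,d/2}(B)}=\cO(\nrm{F}_{L^{d/2}(B)})$. It is unique up to a constant factor.

\item Let $\mathcal Ig=|x|^{1-d}*g$, and let $\Gamma$ be the fundamental solution of the Laplacian. For a closed form $\Omega$ with $\int|\Omega|(1+|x|)^{1-d}<\infty$, put $\mathcal R\Omega=\sum_i\iota_{\rd_i}(\rd_i\Gamma*\Omega)$. Cartan's formula $\ud\iota_{\rd_i}+\iota_{\rd_i}\ud=\rd_i$ gives
\begin{equation}\label{eq:riesz}
\ud\mathcal R\Omega=\Omega,\qquad|\mathcal R\Omega|\lesssim\mathcal I|\Omega|.
\end{equation}
The same holds for closed forms on $\R\times\R^d$, with the sum and the convolution taken in $x$ only.

\item Let $\sP$ be an $Ad$-invariant polynomial of degree $k\le d/2$ on $\g$, identified with its polarization. For two connections $A,A'$ with $a=A-A'$, we have the \emph{transgression formula}
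\begin{equation}\label{eq:trans}
\begin{gathered}
\sP(F)-\sP(F')=\ud T,\qquad T=k\int_0^1\sP(a,F_s,\dots,F_s)\,\ud s,\\
F_s=sF+(1-s)F'-\tfrac{s(1-s)}2[a\wedge a].
\end{gathered}
\end{equation}
It extends from smooth to $W^{1,d/2}_{loc}$ connections by density.
\end{itemize}

We use two facts about a compact, connected and simply connected group $\G$.

\step{(T1)} There are invariant polynomials $\sP_j$, of degrees $k_j\ge2$, with the following property. Let $\pi:V\to Y$ be a principal $\G$-bundle with a connection. Let $\kappa_j$ be the Chern--Weil form of $\sP_j$ on $Y$, and $\theta_j$ its Chern--Simons form on $V$, so that $\ud\theta_j=\pi^*\kappa_j$. Then $\theta_j$ restricts on each fiber to a fixed bi-invariant $(2k_j-1)$-form $\vartheta_j$. For each $l\ge1$, with $J_l=\{j:2k_j-1=l\}$, the homomorphism
\[
\per:\pi_l(\G)\to\R^{J_l},\qquad[\phi]\mapsto\Big(\int_{\mathbb S^l}\phi^*\vartheta_j\Big)_{j\in J_l}
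\]
has finite kernel, and its image is a lattice of full rank.

This combines the description of $H^*(\G;\R)$ by transgression \cite[Chapter~VI]{GHV} with the Cartan--Serre theorem \cite{FHT}. In particular, $\pi_{d-1}(\G)$ is infinite exactly when $2k_j=d$ for some $j$. Also $\pi_2(\G)=0$, and $\pi_3(\G)$ is infinite if $\G$ is nontrivial.

\step{(T2)} If $K\ge1$, a nullhomotopic $K$-Lipschitz map $\mathbb S^{d-1}\to\G$ has a $CK$-Lipschitz homotopy $\mathbb S^{d-1}\times[0,1]\to\G$ to the constant $Id$ \cite[Theorem~B]{CDMW}.

\section{Controlled lifts}\label{sec:lift}

In this section and in Section~\ref{subsec:patch} we work on $\R^n$ with $n\ge3$. We will take $n=d$, except in Section~\ref{sec:hyp}.

\subsection{Scale functions}

A \emph{scale function} is a $1$-Lipschitz function $\rho:\R^n\to(0,\infty)$. Choose balls $B_\alpha=B_{r_\alpha}(x_\alpha)$ with $r_\alpha=\rho(x_\alpha)/100$, such that $\{\frac15B_\alpha\}$ is a maximal disjoint family. The following properties are immediate from the Lipschitz condition.
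\begin{itemize}
\item The balls $\frac12B_\alpha$ cover $\R^n$.
\item The balls $50B_\alpha$ have bounded overlap, and $\rho\simeq r_\alpha$ on $50B_\alpha$.
\item If $2B_\alpha$ meets $2B_\beta$, then $4B_\alpha\subset10B_\beta$.
\end{itemize}
Fix $\chi_\alpha\in C^\infty_c(B_\alpha)$ with $\sum\chi_\alpha^2=1$ and $|\rd^l\chi_\alpha|\lesssim_lr_\alpha^{-l}$.

\begin{lemma}\label{lem:smooth}
Let $Z$ be a closed submanifold of a Euclidean space, and let $\sigma$ be a scale function. Suppose that $g:\R^n\to Z$ has oscillation at most $\delta$ on each ball $B_{\sigma(x)}(x)$, where $\delta$ is small depending on $Z$. Then there is a smooth $\bar g:\R^n\to Z$ with $|g-\bar g|\le2\delta$ and $|\rd^l\bar g|\lesssim_l\sigma^{-l}$.
\end{lemma}

\begin{proof}
Using the cover associated with $\sigma$, project $\sum\chi_\alpha^2\,g(x_\alpha)$ to the nearest point of $Z$.
\end{proof}

\begin{lemma}\label{lem:tri}
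For each scale function $\sigma$ there is a locally finite linear triangulation $\cT$ of $\R^n$ with the following properties. Each simplex is similar to one from a finite list depending only on $n$. On each simplex of positive dimension, $\sigma$ is comparable to the diameter.
\end{lemma}

\begin{proof}
Take the maximal closed dyadic cubes $Q$ with $10\operatorname{diam}Q\le\inf_Q\sigma$. On such a cube $\sigma\le22\operatorname{diam}Q$, so the sizes of touching cubes differ by a factor of at most $2$. Assign to each point the relatively open face containing it in a smallest cube containing it. These faces form a decomposition of $\R^n$ into convex cells, and the boundary of each cell is a union of boundedly many cells of comparable size. Take the barycentric subdivision.
\end{proof}

\subsection{The lifting proposition}

Let $\G$ be compact, connected and simply connected. Fix a principal $\G$-bundle $\pi:V\to Y$ of closed manifolds with a connection, and let $\kappa_j,\theta_j$ be as in (T1).

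\begin{proposition}\label{prop:lift}
Let $\sigma$ be a scale function, and let $u:\R^n\to Y$ be smooth with $|\rd u|\le\sigma^{-1}$. Suppose that for every $j$ there is a smooth form $b_j$ with
\[
\ud b_j=u^*\kappa_j,\qquad|b_j|\le\sigma^{1-2k_j}.
\]
Then there is a locally Lipschitz map $W:\R^n\to V$ with $\pi\circ W=u$ and $|\rd W|\lesssim\sigma^{-1}$.
\end{proposition}

\begin{proof}
Let $\cT$ be given by Lemma~\ref{lem:tri}. Call a map \emph{controlled} on a simplex if it is $C$-Lipschitz after an affine identification with the standard simplex. Here $C$ may grow in the course of the proof, but depends only on $n$ and the bundle.

We show by induction on $l$ that $u$ has a locally Lipschitz lift on all of $\R^n$ which is controlled on the simplices of dimension at most $l$. The case $l=n$ is the proposition. The case $l=0$ holds because $\R^n$ is contractible. Let $l\ge1$, and let $W$ be a lift which is controlled on the skeleton $\cT^{(l-1)}$.

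\step{Step 1: Filling one simplex} We claim that on each $l$-simplex $\tau$ there is a controlled lift $W_\tau$ which agrees with $W$ on $\rd\tau$.

Parallel transport along the rays from the barycenter gives a controlled lift $s$ on $\tau$, since the curvature of $V$ is bounded and $u$ is controlled. Write $W=sg$. Then $g|_{\rd\tau}$ is controlled and nullhomotopic. By Arzel\`a--Ascoli, the nullhomotopic $C$-Lipschitz maps from the boundary of the standard simplex to $\G$ have a finite, arbitrarily fine net in $C^0$. Fix a Lipschitz extension of each element of the net. On a collar of $\rd\tau$, join $g|_{\rd\tau}$ to a nearby element by linear interpolation followed by $\Pi$. This gives a controlled extension of $g|_{\rd\tau}$, and the claim follows.

Write $W=W_\tau\phi_\tau$ on $\tau$, where $\phi_\tau:(\tau,\rd\tau)\to(\G,Id)$. Let $\theta=(\theta_j)_{j\in J_l}$ and $b=(b_j)_{j\in J_l}$. The form $\theta$ is closed on the pullback bundle over $\tau$, because its differential comes from an $(l+1)$-form on $\tau$. In that bundle, the cycle $W-W_\tau$ is homologous to the sphere $\phi_\tau$ in one fiber. Therefore
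\begin{equation}\label{eq:period}
\int_\tau W^*\theta=\int_\tau W_\tau^*\theta+\per[\phi_\tau].
\end{equation}

\step{Step 2: Rounding} By Stokes' theorem, $\tau\mapsto\int_\tau(W^*\theta-b)$ is an $l$-cocycle on $\cT$ with values in $\R^{J_l}$. Since $\R^n$ is contractible, it equals $\delta e$ for some $(l-1)$-cochain $e$. By (T1) there is an $(l-1)$-cochain $e'$ with values in $\pi_l(\G)$ such that $|e-\per e'|\lesssim1$. If $J_l$ is empty, take $e'=0$.

Set $c_\tau=[\phi_\tau]-\delta e'(\tau)\in\pi_l(\G)$. By \eqref{eq:period},
\[
\per c_\tau=\int_\tau b-\int_\tau W_\tau^*\theta+\delta(e-\per e')(\tau).
\]
All three terms are bounded. By (T1), the classes $c_\tau$ lie in a fixed finite set. Hence they have controlled representatives $\phi'_\tau:(\tau,\rd\tau)\to(\G,Id)$.

\step{Step 3: Correcting the lift} Define $g:\cT^{(l)}\to\G$ by $g=\phi_\tau^{-1}\phi_\tau'$ on each $l$-simplex $\tau$. It equals $Id$ on $\cT^{(l-1)}$, and its class on $\tau$ is $-\delta e'(\tau)$. These classes form a coboundary, so $g$ is nullhomotopic. Indeed, take the homotopy from $Id$ to $Id$ on $\cT^{(l-1)}$ which is constant on $\cT^{(l-2)}$ and traces out $\pm e'$ on the $(l-1)$-simplices. With the appropriate sign, the obstruction to extending it to a nullhomotopy of $g$ vanishes on each $\tau$.

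By homotopy extension, $g$ extends continuously to $\R^n$. Approximating relative to $\cT^{(l)}$, we may take the extension to be locally Lipschitz. The lift $Wg$ equals $W_\tau\phi'_\tau$ on each $l$-simplex, so it is controlled there.
\end{proof}

\section{From local gauges to a global gauge}\label{sec:patch}

\subsection{The patching proposition}\label{subsec:patch}

Let $A\in W^{1,n/2}_{loc}(\R^n)$, and let $\rho$ be a scale function with associated cover $\{B_\alpha\}$.

\begin{definition}\label{def:atlas}
An \emph{$\eta$-atlas} is a family $O_\alpha\in\cG^{2,n/2}(10B_\alpha)$ such that $A_\alpha=A^{O_\alpha}$ and $O_{\beta\alpha}=O_\beta O_\alpha^{-1}$ satisfy:
\begin{enumerate}
\item[(a)] if $2B_\alpha$ meets $2B_\beta$, then $O_{\beta\alpha}$ is continuous on $2B_\alpha$, with oscillation at most $\eta$;
\item[(b)] $\int_{10B_\alpha}(|A_\alpha|+|F|^{1/2})^{n-1}\le r_\alpha$.
\end{enumerate}
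\end{definition}

We set $f_1=\sum_\alpha1_{10B_\alpha}|A_\alpha|$, and note the identity
\begin{equation}\label{eq:dO}
\rd_iO_{\beta\alpha}=O_{\beta\alpha}A_{\alpha,i}-A_{\beta,i}O_{\beta\alpha}.
\end{equation}

\begin{proposition}\label{prop:patch}
Let $\G$ be compact, connected and simply connected, and suppose that $A$ has an $\eta$-atlas with $\eta$ sufficiently small. Let $w\ge\rho^{-1}$ be locally Lipschitz with $|\rd w|\lesssim w/\rho$. Assume that for each $j$ with $2k_j\le n$ there is a form $\beta_j$ with
\begin{equation}\label{eq:prim}
\ud\beta_j=\sP_j(F),\qquad r_\alpha^{-n}\int_{2B_\alpha}|\beta_j|\lesssim w(x_\alpha)^{2k_j-1}\quad\text{for all }\alpha.
\end{equation}
Then there is $O\in\cG^{2,n/2}_{loc}(\R^n)$ such that, almost everywhere and for each $i$,
\begin{equation}\label{eq:ptwise}
|A^O|\lesssim w+f_1,\qquad|\rd_iA^O|\lesssim w^2+f_1^2+\sum_\alpha1_{10B_\alpha}|\rd_iA_\alpha|.
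\end{equation}
Moreover, $P_\alpha=OO_\alpha^{-1}$ obeys
\begin{equation}\label{eq:osc}
|P_\alpha(x)-P_\alpha(y)|\le\cO(\eta)+Cw(x_\alpha)|x-y|\qquad(x,y\in2B_\alpha).
\end{equation}
If the $O_\alpha$ are smooth, so is $O$.
\end{proposition}

\begin{proof}
\step{Step 1: A classifying map} Color the balls with $m=m(n)$ colors so that intersecting balls have different colors. Let $\iota_\alpha:\R^N\to(\R^N)^m$ be the inclusion of the factor given by the color of $B_\alpha$. Set
\[
V=\{U\in\R^{mN\times N}:U^TU=Id\},\qquad Y=V/\G,
\]
where $\G$ acts on the right, and embed $Y$ in a Euclidean space. The orthogonal projection $\omega$ of $U^T\ud U$ to $\g$ is a connection on $\pi:V\to Y$. For maps $U$ into $V$ and $O$ into $\G$, we have $(UO^{-1})^*\omega=(U^*\omega)^O$.

Define
\[
U=\sum_\beta\chi_\beta\iota_\beta O_\beta:\R^n\to V,\qquad U_\alpha=UO_\alpha^{-1}=\sum_\beta\chi_\beta\iota_\beta O_{\beta\alpha}\quad\text{on }2B_\alpha.
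\]
The map $u=\pi U$ equals $\pi U_\alpha$ on $2B_\alpha$. By (a), it has oscillation $\cO(\eta)$ on each ball $B_{\eta\rho(x)}(x)$. Lemma~\ref{lem:smooth} gives a smooth $\bar u:\R^n\to Y$ with $|u-\bar u|=\cO(\eta)$ and $|\rd\bar u|\lesssim\rho^{-1}$. For every lift $W$ of $\bar u$, the matrix $W^TU$ is within $\cO(\eta)$ of $\G$.

\step{Step 2: Rough primitives of $\bar u^*\kappa_j$} For a smooth local lift $W$ of $\bar u$, set $\bar U=W\,\Pi(W^TU)$. By the equivariance of $\Pi$, this does not depend on $W$. Hence $\bar U$ is a global lift of $\bar u$ in $W^{2,n/2}_{loc}$.

The connection $A'=\bar U^*\omega$ is locally gauge equivalent to $W^*\omega$. Its curvature therefore obeys $|F'|\lesssim\rho^{-2}$ and $\sP_j(F')=\bar u^*\kappa_j$. Near a given point of $2B_\alpha$, choose $W$ with $|\rd W|\lesssim\rho^{-1}$. Since $\bar UO_\alpha^{-1}=W\,\Pi(W^TU_\alpha)$, \eqref{eq:dO} gives
\[
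|A-A'|=|A_\alpha-(\bar UO_\alpha^{-1})^*\omega|\lesssim\rho^{-1}+f_1.
\]

Let $2k_j\le n$. By \eqref{eq:trans}, $\sP_j(F)-\bar u^*\kappa_j=\ud T_j$ with $|T_j|\lesssim(\rho^{-1}+f_1+|F|^{1/2})^{2k_j-1}$. Set $b_j^0=\beta_j-T_j$. By (b) and \eqref{eq:prim},
\[
\ud b^0_j=\bar u^*\kappa_j,\qquad r_\alpha^{-n}\int_{2B_\alpha}|b_j^0|\lesssim w(x_\alpha)^{2k_j-1}.
\]

\step{Step 3: Smooth primitives} We use de Rham's regularization at a variable scale. Let $\tilde r=c\sum\chi_\alpha^2r_\alpha$, with $c$ so small that $|\rd\tilde r|\le\frac12$ and $\tilde r\le r_\alpha$ on $B_\alpha$. For $|y|\le1$, the map $\varphi_y(x)=x+\tilde r(x)y$ is a diffeomorphism of $\R^n$. Fix $\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$, and set
\[
\mathcal Sb=\int\zeta(y)\,\varphi_y^*b\,\ud y.
\]
The operator $\mathcal S$ commutes with $\ud$. The substitution $z=\varphi_y(x)$ shows that $\mathcal Sb$ is smooth, and that $|\mathcal Sb(x)|$ is bounded by a constant times the average of $|b|$ over $B_{\tilde r(x)}(x)$. For a smooth closed form $\Omega$, the homotopy formula for $s\mapsto\varphi_{sy}$ gives
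\[
\Omega-\mathcal S\Omega=\ud\mathcal H\Omega,\qquad|\mathcal H\Omega(x)|\lesssim\tilde r(x)\sup_{B_{\tilde r(x)}(x)}|\Omega|.
\]
Thus $b_j=\mathcal Sb_j^0+\mathcal H\bar u^*\kappa_j$ is smooth, $\ud b_j=\bar u^*\kappa_j$, and $|b_j|\lesssim w^{2k_j-1}$. If $2k_j>n$, we take $b_j=0$.

\step{Step 4: The gauge} Since $|\rd w|\lesssim w/\rho\le w^2$, the function $\sigma=c/w$ is a scale function for small $c$. For small $c$, Proposition~\ref{prop:lift} also applies to $\bar u$ and the $b_j$. It gives a lift $W$ with $|\rd W|\lesssim w$. By Lemma~\ref{lem:smooth} there is a smooth $\bar W:\R^n\to V$ with $|\bar W-W|=\cO(\eta)$ and $|\rd^l\bar W|\lesssim_lw^l$.

Define $O=\Pi(\bar W^TU)$. On $2B_\alpha$,
\[
P_\alpha=\Pi\Big(\sum_\beta\chi_\beta\bar W^T\iota_\beta O_{\beta\alpha}\Big),\qquad A^O=(A_\alpha)^{P_\alpha}.
\]
Now \eqref{eq:osc} follows from (a), and \eqref{eq:ptwise} follows from the chain rule and \eqref{eq:dO}.
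\end{proof}

\subsection{The Coulomb atlas}

Now let $n=d$, and suppose that the scale function satisfies
\begin{equation}\label{eq:small}
\nrm{F}_{L^{d/2}(B_{\rho(x)}(x))}\le\eps\qquad\text{for all }x.
\end{equation}
Let $O_\alpha$ be Uhlenbeck's gauge on $20B_\alpha$, and put
\[
\eps_\alpha=\nrm{F}_{L^{d/2}(20B_\alpha)},\qquad f=\sum_\alpha1_{10B_\alpha}\big(|\rd A_\alpha|+|A_\alpha|^2\big).
\]
The continuity of transition maps between Coulomb gauges is known \cite{Ri,Sh,Si}. We include the short proof of the version that we need.

\begin{lemma}\label{lem:atlas}
If $\eps$ is small and $2B_\alpha$ meets $2B_\beta$, then $O_{\beta\alpha}$ is continuous on $2B_\alpha$ with oscillation $\cO(\eps_\alpha+\eps_\beta)$. In particular, $\{O_\alpha\}$ is an $\eta$-atlas with $\eta=\cO(\eps)$. If $\frac d2\le p<d$ and $\eps$ is small depending on $p$, then
\begin{equation}\label{eq:f}
\nrm{f_1}_{L^{p^*}}+\nrm{f}_{L^p}\lesssim\nrm{F}_{L^p}.
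\end{equation}
\end{lemma}

\begin{proof}
We use the following observation. Let $\mathcal Q$ be a linear operator with $|\mathcal Qg|\lesssim\mathcal I|g|$, and let $\frac d2\le q<d$. Suppose that $Z\in L^d(\R^d)$ solves $Z=\mathcal Q(bZ+H)$, where $\nrm{b}_{L^d}$ is small and $H\in L^{d/2}\cap L^q$. Then $\nrm{Z}_{L^{q^*}}\lesssim\nrm{H}_{L^q}$, because $Z\mapsto\mathcal Q(bZ)$ is a contraction on both $L^d$ and $L^{q^*}$.

Rescale so that $r_\alpha=1$, and let $g=O_{\beta\alpha}$. By \eqref{eq:dO} and the Coulomb conditions, on $4B_\alpha$ we have
\[
\Delta g=\sum_i\big(\rd_ig\,A_{\alpha,i}-A_{\beta,i}\,\rd_ig\big),\qquad\nrm{\rd g}_{L^d}=\cO(\eps_\alpha+\eps_\beta).
\]
Let $\psi\in C_c^\infty(4B_\alpha)$ equal $1$ on $2B_\alpha$, and let $\bar g$ be the mean of $g$. Apply the observation to $Z=\rd(\psi(g-\bar g))$, with $\mathcal Q=\rd\Delta^{-1}$ and $q=2d/3$. The terms in $H$ contain a derivative of $\psi$, and $\nrm{H}_{L^q}\lesssim\nrm{\rd g}_{L^d}$ by the Sobolev--Poincar\'e inequality. Hence $\nrm{\rd g}_{L^{2d}(2B_\alpha)}=\cO(\eps_\alpha+\eps_\beta)$, and Morrey's inequality bounds the oscillation. Condition (b) follows from H\"older's inequality.

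Next, let $\psi\in C_c^\infty(20B_\alpha)$ equal $1$ on $10B_\alpha$. Then $Z=\psi A_\alpha$ solves
\[
(\ud+\ud^*)Z=-\tfrac12[A_\alpha\wedge Z]+H,\qquad|H|\lesssim1_{20B_\alpha}(|F|+|A_\alpha|).
\]
Here $\nrm{H}_{L^p}\lesssim\nrm{F}_{L^p(20B_\alpha)}$, since $p<d$. The observation and the Calder\'on--Zygmund estimate give
\begin{equation}\label{eq:interior}
\nrm{A_\alpha}_{L^{p^*}(10B_\alpha)}+\nrm{\rd A_\alpha}_{L^p(10B_\alpha)}\lesssim\nrm{F}_{L^p(20B_\alpha)}.
\end{equation}
Since $\nrm{|A_\alpha|^2}_{L^p}\le\nrm{A_\alpha}_{L^d}\nrm{A_\alpha}_{L^{p^*}}$, summing over $\alpha$ gives \eqref{eq:f}.
\end{proof}

Let $\G$ be simply connected. For $2\le k\le d/2$, define
\[
h_k(x)=\int_{\R^d}\frac{|F(y)|^k}{(|x-y|+\rho(x))^{d-1}}\,\ud y,\qquad v=\sum_{j\,:\,2k_j\le d}h_{k_j}^{1/(2k_j-1)},\qquad w=\rho^{-1}+v.
\]
Suppose that these functions are finite. Directly from the definition,
\[
h_k\le\mathcal I|F|^k,\qquad|\rd h_k|\lesssim h_k/\rho,\qquad r_\alpha^{-d}\int_{2B_\alpha}\mathcal I|F|^k\lesssim h_k(x_\alpha).
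\]
By \eqref{eq:riesz}, Proposition~\ref{prop:patch} applies with $\beta_j=\mathcal R\sP_j(F)$. We obtain a gauge transformation $O$ which obeys \eqref{eq:osc} and
\begin{equation}\label{eq:key}
|A^O|\lesssim w+f_1,\qquad|A^O|^2+|\rd A^O|\lesssim w^2+f.
\end{equation}
Note that $v=0$ when $d=3$.

\section{Estimates for the global gauge}\label{sec:bounds}

\subsection{Reductions}\label{subsec:red}

The following reductions apply to Theorems~\ref{thm:main}, \ref{thm:sub}, \ref{thm:ball} and \ref{thm:whole}.

\step{Passing to $\R^d$} We reflect across the boundary, as in \cite{OT}. If $F\in L^{d/2}(B_R)$, then $r_c>0$, so by \eqref{eq:OT} we may assume $A\in W^{1,d/2}(B_R)$. By the trace theorem there is $\Psi\in W^{2,d/2}(B_R;\g)$ with $\Psi=0$ and $\rd_r\Psi=A_r$ on $\rd B_R$. After the gauge transformation $\exp\Psi$, we have $A_r=0$ on $\rd B_R$.

Extend $A$ by pulling it back under the inversion in $\rd B_R$. The traces match, so the extension lies in $W^{1,d/2}_{loc}(\R^d)$. For $p\ge d/2$,
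\[
\int_{\R^d\setminus B_R}|F|^p=\int_{B_R}(|y|/R)^{4p-2d}|F|^p\le\int_{B_R}|F|^p.
\]
The inversion is $1$-Lipschitz outside $B_R$ and preserves the $L^{d/2}$ norm of $F$. So if $r_c\ge r$ on $B_R$, the extension has $\nrm{F}_{L^{d/2}(B_{r/2}(x))}\le2\eps_*$ for all $x\in\R^d$.

\step{Passing to a simply connected group} Write $\g=\mathfrak z\oplus\g'$, with $\mathfrak z$ the center and $\g'$ semisimple. The two components of $A$ decouple.

For the central one, $A_{\mathfrak z}-\mathcal RF_{\mathfrak z}=\ud\phi$ for some $\phi\in W^{2,d/2}_{loc}(\R^d;\mathfrak z)$. The gauge transformation $\exp\phi$ replaces $A_{\mathfrak z}$ by $\mathcal RF_{\mathfrak z}$, which obeys
\[
\nrm{\mathcal RF_{\mathfrak z}}_{L^{p^*}}+\nrm{\rd\mathcal RF_{\mathfrak z}}_{L^p}\lesssim\nrm{F}_{L^p},\qquad d/2\le p<d.
\]
This is enough in all four theorems.

For the other component, we use gauge transformations with values in the compact simply connected group $\G'$ with Lie algebra $\g'$. We then map them to $\G$ by the natural homomorphism, which induces an isomorphism on $\pi_{d-1}$. So we may assume that $\G$ is connected and simply connected.

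\step{Small curvature} Suppose that $\nrm{F}_{L^{d/2}(\R^d)}\le\eps$. Apply Uhlenbeck's lemma and \eqref{eq:interior} on balls of radius tending to infinity. By the identity $\rd O=OA-A^OO$, the gauge transformations are bounded in $W^{2,d/2}_{loc}$. A weak limit gives a gauge with $\nrm{\tA}_{L^{p^*}}+\nrm{\rd\tA}_{L^p}\lesssim\nrm{F}_{L^p}$. This proves the four theorems in this case, with $O_{(\infty)}=Id$.

\smallskip
From now on $\nrm{F}_{L^{d/2}(\R^d)}>\eps$. In the critical case we use only that $\nrm{F}_{L^{d/2}(\R^d)}\lesssim M$ and $M\gtrsim1$. Define
\begin{equation}\label{eq:rho}
\rho(x)=\sup\{t>0:\nrm{F}_{L^{d/2}(B_t(x))}\le\eps\}.
\end{equation}
This is a scale function, and equality holds in \eqref{eq:small}. In particular,
\begin{equation}\label{eq:max}
\rho^{-d}\lesssim\mathcal M(|F|^{d/2}),
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator.

\subsection{The weak-type estimate}

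\begin{proof}[Proof of Theorem~\ref{thm:main}, except for the last assertion]
By \eqref{eq:max}, $\nrm{\rho^{-1}}_{L^{d,\infty}}\lesssim M^{1/2}$. Apply the Hardy--Littlewood--Sobolev inequality to $|F|^k\in L^{d/(2k)}$, in its weak form when $2k=d$. We get
\begin{equation}\label{eq:hls}
\nrm{h_k^{1/(2k-1)}}_{L^d}\lesssim M^{\frac k{2k-1}}\quad(2k<d),\qquad
\nrm{h_{d/2}^{1/(d-1)}}_{L^{d,\infty}}\lesssim M^{\frac d{2(d-1)}}.
\end{equation}
Since $k\ge2$, all these exponents are at most $2/3$. Hence
\begin{equation}\label{eq:w}
\nrm{w}_{L^{d,\infty}}\lesssim M^{\gamma/2}.
\end{equation}
By \eqref{eq:f}, $\nrm{f}_{L^{d/2}}\lesssim M$. Now \eqref{eq:key} gives $\nrm{A^O}_{L^{d,\infty}}\lesssim M^{\gamma/2}\lesssim M$ and $\nrm{\rd A^O}_{L^{d/2,\infty}}\lesssim M^\gamma$.
\end{proof}

\subsection{The subcritical estimate}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
By scaling, assume $\nrm{F}_{L^p}=1$. H\"older's inequality gives $\rho\gtrsim1$, and \eqref{eq:max} gives $\nrm{\rho^{-2}}_{L^p}\lesssim1$. Thus $\nrm{\rho^{-1}}_{L^q}\lesssim1$ for all $q\ge2p$, including $q=p^*$.

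Let $2\le k\le d/2$. We have $\int_{B_\alpha}|F|^k\lesssim r_\alpha^{d-2k}$, and the kernel in the definition of $h_k$ is comparable to a constant as $y$ ranges over $B_\alpha$. Therefore $h_k\lesssim\mathcal I(\rho^{-2k})$. Define $s$ by $\frac1s=\frac{2k-1}{p^*}+\frac1d$. Since $p^*>d$,
\[
\frac1{2ks}\le\frac12\Big(\frac1{p^*}+\frac1d\Big)=\frac1{2p}.
\]
So $1<p/k\le s<d$ and $\nrm{\rho^{-2k}}_{L^s}\lesssim1$. By Hardy--Littlewood--Sobolev, $\nrm{h_k^{1/(2k-1)}}_{L^{p^*}}\lesssim1$.

Hence $\nrm{w}_{L^{p^*}}\lesssim1$, and the first claim follows from \eqref{eq:key} and \eqref{eq:f}. If $d=3$, then $w^2=\rho^{-2}$ is bounded in $L^p$, which gives the second claim. The abelian case was settled in Section~\ref{subsec:red}.
\end{proof}

\subsection{The estimate on a ball}

\begin{proof}[Proof of Theorem~\ref{thm:ball} when $\pi_{d-1}(\G)\ne0$]
If $0\le g\le H$ and $\nrm{g}_{L^{d,\infty}}\le K$, then integrating the distribution function gives
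\begin{equation}\label{eq:log}
\int_{B_R}g^d\lesssim K^d\log(2+RH/K).
\end{equation}
Let $L=\log(2+R/(rM^{1/2}))$. Since $\rho\ge r/2$, \eqref{eq:log} gives $\nrm{\rho^{-1}}^2_{L^d(B_R)}\lesssim ML^{2/d}$. By \eqref{eq:hls}, the terms of $v$ with $2k_j<d$ contribute at most $M^\gamma$ to $\nrm{w}_{L^d}^2$.

A term with $2k_j=d$ occurs only if $\pi_{d-1}(\G)$ is infinite. For $t\ge r$ we have $\int_{B_t(x)}|F|^{d/2}\lesssim\min(M^{d/2},(t/r)^d)$. Therefore
\[
h_{d/2}\lesssim\sum_{t=2^ir,\ i\ge0}t^{1-d}\min\big(M^{d/2},(t/r)^d\big)\lesssim r^{1-d}M^{1/2}.
\]
By \eqref{eq:hls} and \eqref{eq:log}, this term contributes at most $M^{d/(d-1)}L^{2/d}$. Altogether
\begin{equation}\label{eq:wball}
\nrm{w}^2_{L^d(B_R)}\lesssim\Phi(M,R/r),
\end{equation}
and the first inequality of the theorem follows from \eqref{eq:key}.

For the second, let $\Lambda=R/r$. Covering $B_R$ by balls of radius $r$ gives $M\lesssim\Lambda^2$. Thus $L^{2/d}\lesssim\Lambda^2/M$, and each term of $\Phi$ is $\lesssim\Lambda^{2\gamma}$.
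\end{proof}

When $\pi_{d-1}(\G)=0$, Theorem~\ref{thm:ball} follows from the last assertion of Theorem~\ref{thm:main}, which we prove next.

\section{Necks}\label{sec:neck}

We keep the reductions of Section~\ref{subsec:red}, the Coulomb atlas, and the gauge $O$ from \eqref{eq:key}. A \emph{neck} is an annulus
\[
\cN=\{a<|x-z|<b\}\quad\text{on which}\quad\tfrac14|x-z|\le\rho(x)\le4|x-z|.
\]
Here $a$ and $b$ are integer powers of $2$ with $b\ge2^{10}a$, and $b=\infty$ is allowed. A long neck makes a large contribution to $\int\rho^{-d}$ even if it carries no curvature. We therefore change the gauge there.

\subsection{Changing the gauge in a neck}

\begin{lemma}\label{lem:neck}
On each neck there is $O_\cN\in\cG^{2,d/2}_{loc}(\cN)$ such that $O_\cN O_\alpha^{-1}$ has oscillation $\cO(\eps)$ on $B_\alpha\cap\cN$ for all $\alpha$. Moreover, with $A_\cN=A^{O_\cN}$ and $f_\cN=|\rd A_\cN|+|A_\cN|^2+\rho^{-1}|A_\cN|$,
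\begin{equation}\label{eq:neck}
\int_\cN f_\cN^{d/2}\lesssim\sum_{\alpha\,:\,B_\alpha\cap\cN\ne\emptyset}\eps_\alpha^{d/2}.
\end{equation}
\end{lemma}

\begin{proof}
Cover $\cN$ by the shells $\Sigma_i=\{2^{i-1}\le|x-z|\le2^{i+1}\}$ with $2a\le2^i\le b/2$. Each shell meets boundedly many $B_\alpha$. Let $\eta_i$ be the sum of the corresponding $\eps_\alpha$.

Fix a triangulation of the model shell, so fine that after rescaling to $\Sigma_i$, the star of each vertex $\mathsf v$ lies in some ball $B_{\alpha(i,\mathsf v)}$. Write $O_{i,\mathsf v}=O_{\alpha(i,\mathsf v)}$. To each oriented edge $\mathsf v\mathsf v'$ assign the value of $O_{i,\mathsf v}O_{i,\mathsf v'}^{-1}$ at its midpoint. By Lemma~\ref{lem:atlas}, the product of these values around a triangle is $Id+\cO(\eta_i)$.

Multiply the $O_{i,\mathsf v}$ on the left by constants, so that the values on a fixed spanning tree are $Id$. The shell is simply connected because $d\ge3$, and the triangulation is fixed. Hence the value on every edge is now $Id+\cO(\eta_i)$. It follows that $O_{i,\mathsf v}-O_{i,\mathsf v'}=\cO(\eta_i)$ wherever the two open stars overlap.

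The set $\Sigma_i\cap\Sigma_{i+1}$ is connected. So the maps $O_{i,\mathsf v}O_{i+1,\mathsf v'}^{-1}$, on the overlaps of the corresponding stars, are all within $\cO(\eta_i+\eta_{i+1})$ of a single element of $\G$. Proceeding inductively in $i$, we multiply all $O_{i+1,\mathsf v'}$ on the left by this element.

Take a partition of unity $\psi_{i,\mathsf v}$ on $\cN$ subordinate to the open stars, with $|\rd^l\psi_{i,\mathsf v}|\lesssim2^{-il}$, and set
\[
O_\cN=\Pi\Big(\sum_{i,\mathsf v}\psi_{i,\mathsf v}O_{i,\mathsf v}\Big).
\]
At a point of $\Sigma_i$, the maps occurring in the sum differ by $\cO(\tilde\eta_i)$, where $\tilde\eta_i=\eta_{i-1}+\eta_i+\eta_{i+1}$. The oscillation bound follows.

Now differentiate $O_\cN O_\alpha^{-1}$. Since $\sum\rd\psi_{i,\mathsf v}=0$, a term in which all derivatives fall on the partition of unity gains the factor $\tilde\eta_i$. By \eqref{eq:dO}, on $\Sigma_i\cap\cN$ we get
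\[
f_\cN\lesssim\tilde\eta_i\rho^{-2}+\sum_\beta1_{10B_\beta}\big(|\rd A_\beta|+|A_\beta|^2+\rho^{-1}|A_\beta|\big),
\]
where only balls $B_\beta$ meeting $\Sigma_{i-1}\cup\Sigma_i\cup\Sigma_{i+1}$ occur. Thus $\nrm{f_\cN}_{L^{d/2}(\Sigma_i)}\lesssim\tilde\eta_i$. Summing over $i$ gives \eqref{eq:neck}.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $\Sigma=\{s<|x-z|<16s\}\subset\cN$, and suppose that $w\le K/s$ on $\Sigma$, with $K\ge1$. There are a smooth map $g_\infty:\mathbb S^{d-1}\to\G$ with $\nrm{g_\infty}_{C^l}\lesssim_lK^l$, and a gauge transformation $O'$ on $\Sigma$, with the following properties.
\begin{enumerate}
\item Near the inner boundary, $O'=O$. Near the outer boundary, $O'=g_\infty(\frac{x-z}{|x-z|})O_\cN$.
\item $|A^{O'}|^2+|\rd A^{O'}|\lesssim K^2s^{-2}+f+f_\cN$ on $\Sigma$.
\end{enumerate}
If $g_\infty$ is nullhomotopic, it may be replaced by $Id$. The roles of the two boundaries may be interchanged.
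\end{lemma}

\begin{proof}
Assume $z=0$ and $s=1$, and let $g=OO_\cN^{-1}$. From $\rd g=gA_\cN-A^Og$ and \eqref{eq:key},
\begin{equation}\label{eq:g}
|\rd g|^2+|\rd^2g|\lesssim K^2+f+f_\cN.
\end{equation}
By \eqref{eq:osc} and Lemma~\ref{lem:neck}, $g$ has oscillation $\cO(\eps)$ on balls of radius $c/K$, for a small $c$. Mollify at that scale and apply $\Pi$. On $\{2\le|x|\le15\}$ this gives a smooth map $\bar g$ with $|g-\bar g|=\cO(\eps)$ and $|\rd^l\bar g|\lesssim_lK^l$. Set $g_\infty(\Theta)=\bar g(6\Theta)$.

Let $g_1=\bar g$ for $|x|\le6$, and $g_1=g_\infty(x/|x|)$ for $|x|\ge6$. In the nullhomotopic case, use instead the homotopy from (T2) on $6\le|x|\le7$, and set $g_1=Id$ for $|x|\ge7$. In both cases $g_1$ is $CK$-Lipschitz. Let $g_2$ be a mollification of $g_1$ at scale $c/K$. Take a radial partition of unity $\psi_1+\psi_2+\psi_3=1$, with transitions in $3<|x|<4$ and $9<|x|<10$, and set
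\[
g'=\Pi(\psi_1g+\psi_2g_2+\psi_3g_1).
\]
Then $g'$ also obeys \eqref{eq:g}, and $O'=g'O_\cN$ has the required properties. The case of interchanged boundaries is symmetric.
\end{proof}

\subsection{The strong estimate}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:main}]
Let $\pi_{d-1}(\G)=0$, and let $\rho$ be given by \eqref{eq:rho}. No $k_j$ equals $d/2$, so $\nrm{v}_{L^d}\lesssim M^{\gamma/2}$ by \eqref{eq:hls}.

\step{Step 1: Concentration points} Note that $\rho(x)\to\infty$ as $|x|\to\infty$. Choose points successively, each minimizing $\rho$ among those $x$ for which $B_{\rho(x)}(x)$ is disjoint from the balls already chosen. Each ball carries the amount $\eps^{d/2}$ of $\int|F|^{d/2}$. So the process ends with a finite set $S$, and $\#S\lesssim M^{d/2}$. By construction,
\begin{equation}\label{eq:S}
\text{for every $x$ there is $y\in S$ with }\rho(y)\le\rho(x)\text{ and }|x-y|\le2\rho(x).
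\end{equation}

Reorder $S$ so that each point is as far as possible from the set of its predecessors. Let $\ell(z)$ be this distance, with $\ell=\infty$ for the first point. Then $|z-z'|\ge\min(\ell(z),\ell(z'))$ for $z\ne z'$. Moreover, for any $t>0$, every point of $S$ is at distance less than $t$ from $\{z\in S:\ell(z)\ge t\}$.

\step{Step 2: The necks} For $z\in S$, let $T_z$ be the set of $s\ge\rho(z)$ such that
\[
\ell(z)\ge10s,\qquad S\cap\{s/10<|y-z|<10s\}=\emptyset,\qquad v\le1/s\ \text{ on }\rd B_s(z).
\]
Suppose that $|x-z|=s\in T_z$. Then $0.9s\le\dist(x,S)\le s$. By \eqref{eq:S} and the Lipschitz condition, $0.45s\le\rho(x)\le2s$. If also $|x-z'|=s'\in T_{z'}$, then
\[
|z-z'|\le3\min(s,s')<\min(\ell(z),\ell(z')),
\]
so $z=z'$.

For each $z$, consider the maximal intervals in $T_z$ whose endpoints $a<b\le\infty$ are powers of $2$ (or infinite), and keep those with $b\ge2^{10}a$. They define a locally finite family of disjoint necks, on which $w\lesssim|x-z|^{-1}$. Call $\{16a\le|x-z|\le b/16\}$ the \emph{core} of the neck.

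Apply Lemma~\ref{lem:surgery}, with $K\simeq1$, at each finite end of each neck. Every $g_\infty$ is nullhomotopic. We obtain a global gauge which agrees with $O$ outside the necks and with $O_\cN$ on the cores. If $E$ is the complement of the cores, then
\begin{equation}\label{eq:after}
|\tA|^2+|\rd\tA|\lesssim1_Ew^2+f+\sum_\cN1_\cN f_\cN.
\end{equation}
By comparing volumes, each $B_\alpha$ meets boundedly many necks. So by \eqref{eq:f} and \eqref{eq:neck}, the last two terms have $L^{d/2}$ norm $\lesssim M$. It remains to bound $\rho^{-1}$ in $L^d(E)$.

\step{Step 3: The complement of the cores} Let $\lambda$ be a large constant. Call $x$ \emph{thick} if there is $z\in S$ with $|x-z|\le\lambda\rho(x)$ such that $\rho(z)$ or $\ell(z)$ lies in $[\rho(x)/\lambda,\lambda\rho(x)]$. Each $z$ accounts for a bounded part of the integral of $\rho^{-d}$ over the thick points. Thus this integral is $\lesssim_\lambda\#S$.

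We claim that if $x$ is not thick and $v(x)<1/(\lambda\rho(x))$, then $x$ lies in a core. Put $t=\rho(x)$, and let $y$ be as in \eqref{eq:S}. Since $x$ is not thick, $\rho(y)<t/\lambda$. Choose $z\in S$ with $\ell(z)\ge t/\lambda$ and $|z-y|<t/\lambda$. Then
\[
\rho(z)\le2t/\lambda,\qquad t/2\le|x-z|\le3t,\qquad\ell(z)>\lambda t,
\]
where the last inequality holds because $x$ is not thick.

Any $y'\in S\cap B_{\lambda t/2}(z)$ is likewise within $t/\lambda$ of a point $z'\in S$ with $\ell(z')>\lambda t$. Since $|z-z'|<\lambda t$, we have $z'=z$. Therefore $S\cap B_{\lambda t/2}(z)\subset B_{t/\lambda}(z)$.

For large $\lambda$, \eqref{eq:S} now shows that $\rho\simeq t$ on $\{2^{-10}t\le|\cdot-z|\le2^{10}t\}$. As $|\rd v|\lesssim v/\rho$, we also have $v\lesssim v(x)$ there, with constants independent of $\lambda$. Hence $[2^{-10}t,2^{10}t]\subset T_z$ for large $\lambda$, which proves the claim.

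It follows that
\[
\int_E\rho^{-d}\lesssim\#S+\int v^d\lesssim M^{\gamma d/2}.
\]
By \eqref{eq:after}, $\nrm{\tA}_{L^d}^2+\nrm{\rd\tA}_{L^{d/2}}\lesssim M^\gamma$.
\end{proof}

\subsection{The whole space}

\begin{proof}[Proof of Theorem~\ref{thm:whole}]
If $\pi_{d-1}(\G)=0$, use Theorem~\ref{thm:main} and take $O_{(\infty)}=Id$. Otherwise, rescale to $R=1$, and replace the function $\rho$ in \eqref{eq:rho} by $\min(\rho,1+|x|)$. We still have \eqref{eq:small}, $\rho\ge r$ and $\nrm{\rho^{-1}}_{L^{d,\infty}}\lesssim M^{1/2}$. So \eqref{eq:w} and \eqref{eq:wball} remain valid, the latter also on $B_4$.

Since $\rho\ge|x|-1$, the set $\cN=\{|x|>4\}$ is a neck. If $B_\alpha$ meets $\cN$, then $20B_\alpha$ avoids $B_1$. Thus \eqref{eq:neck} gives $\nrm{f_\cN}_{L^{d/2}}\lesssim1$.

On $\Sigma=\{4<|x|<64\}$, the function $w$ is comparable to a constant. By \eqref{eq:w}, Lemma~\ref{lem:surgery} applies with $K\simeq M^{\gamma/2}$. Let $O_{(\infty)}(x)=g_\infty(x/|x|)$. Use the gauge $O$ on $B_4$, the gauge $O'$ on $\Sigma$, and $O_{(\infty)}O_\cN$ for $|x|\ge64$. In the last region,
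\[
\tA=-O_{(\infty);x}+O_{(\infty)}A_\cN O_{(\infty)}^{-1},
\]
and the derivative of the second term is $\lesssim Kf_\cN$. With $\hat A=\tA+\chi O_{(\infty);x}$, we conclude that
\[
\nrm{\hat A}_{\dot W^{1,d/2}}\lesssim\Phi(M,1/r)+K^2\lesssim\Phi(M,1/r).
\]
If the topological class is trivial, then $g_\infty$ is nullhomotopic by \cite[Proposition~1.6]{OT}. Lemma~\ref{lem:surgery} then allows us to replace it by $Id$.
\end{proof}

\section{A spacetime gauge for the hyperbolic Yang--Mills equation}\label{sec:hyp}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
As in Section~\ref{subsec:red}, we may assume that $\G$ is connected and simply connected. We apply Proposition~\ref{prop:patch} with $n=5$.

\step{Step 1: The scale function} The energy density $e=\sum_{\mu<\nu}|F_{\mu\nu}|^2$ satisfies
\begin{equation}\label{eq:cons}
\rd_te=\operatorname{div}_x\mathbf p,\qquad|\mathbf p|\le e,
\end{equation}
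where $\mathbf p$ is the momentum density. Choose a smooth $\tau:\R\to I$ with relatively compact range, such that $|\tau'|\le1$ and $\tau(t)=t$ on $J$. Replace $A$ by its pullback under $(t,x)\mapsto(\tau(t),x)$, and $e$ by $e(\tau(t),x)$. Then $A$ is smooth on $\R^5$ and $|F|^2\le e$. Also $\int e\,\ud x=\cE$, and \eqref{eq:cons} holds with $\mathbf p$ replaced by $\tau'\mathbf p$.

Let $\rho_0(t,x)=\sup\{s:\int_{B_s(x)}e(t)\le\eps^2\}$. Integrating \eqref{eq:cons} over truncated cones gives
\[
\rho_0(t',x')\ge\rho_0(t,x)-|t-t'|-|x-x'|.
\]
Thus $\rho=\frac12\min(\rho_0,1+|x|)$ is a scale function on $\R^5$. As in \eqref{eq:max}, $\nrm{\rho^{-1}(t)}_{L^{4,\infty}}\lesssim(1+\cE)^{1/4}$.

\step{Step 2: The atlas} Let $(t_\alpha,x_\alpha)$ be the center of $B_\alpha$, and let $D_\alpha=B_{20r_\alpha}(x_\alpha)\subset\R^4$. For $|t-t_\alpha|\le20r_\alpha$ we have $\int_{D_\alpha}e(t)\le\eps^2$. Let $O_\alpha(t)$ be Uhlenbeck's gauge for $A_x(t)$ on $D_\alpha$.

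The linearization of the Coulomb conditions is a small perturbation of the Neumann Laplacian. By the implicit function theorem and uniqueness, $O_\alpha$ can be chosen smooth in $(t,x)$. We multiply it by a function of $t$, found by solving an ODE in $\G$, to arrange that $\int_{D_\alpha}A_{\alpha,0}\,\ud x=0$.

In this gauge, $\rd_jA_0=\rd_tA_j+[A_0,A_j]-F_{0j}$. The field $\rd_tA_x$ is divergence free and tangent to $\rd D_\alpha$, so it is orthogonal to $\rd_xA_0$. Hence
\[
\nrm{\rd_xA_0}_{L^2}\lesssim\nrm{F}_{L^2}+\nrm{A_x}_{L^4}\nrm{A_0}_{L^4},
\]
and the last term can be absorbed by the Sobolev--Poincar\'e inequality. So all five components obey
\begin{equation}\label{eq:slice}
\nrm{A_\alpha(t)}_{L^4(D_\alpha)}+\nrm{\rd_xA_\alpha(t)}_{L^2(D_\alpha)}=\cO(\nrm{F(t)}_{L^2(D_\alpha)}).
\end{equation}

At each time, $O_{\beta\alpha}$ has oscillation $\cO(\eps)$ on $B_{2r_\alpha}(x_\alpha)$, by the proof of Lemma~\ref{lem:atlas}. By \eqref{eq:dO} and \eqref{eq:slice}, its mean over that ball has time derivative $\cO(\eps/r_\alpha)$. This gives (a) in Definition~\ref{def:atlas}, and (b) follows from \eqref{eq:slice}.

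\step{Step 3: The primitives} Only polynomials with $k_j=2$ have $2k_j\le5$. For these, let $\beta_j=\mathcal R\sP_j(F)$, with convolution in $x$. Set
\[
h(t,x)=\int_{\R^4}\frac{e(t,y)}{(|x-y|+\rho(t,x))^3}\,\ud y,\qquad w=\rho^{-1}+h^{1/3}.
\]
Using \eqref{eq:cons} and an integration by parts for the time derivative, we get $|\rd_{t,x}h|\lesssim h/\rho$. Thus $h$ is comparable to a constant on $2B_\alpha$, and \eqref{eq:prim} holds. Since $h\le\mathcal Ie$, we have $\nrm{w(t)}_{L^{4,\infty}}\lesssim(1+\cE)^{1/3}$.

Now \eqref{eq:ptwise} and \eqref{eq:slice} give the stated bounds for $\tA_{t,x}$ and $\rd_x\tA_{t,x}$. The bound for $\rd_t\tA_j$ follows from $\rd_t\tA_j=\tilde F_{0j}+\rd_j\tA_0-[\tA_0,\tA_j]$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

To bound $\rd\tA$ from below, we need to control a Chern--Simons form by commutators.

\begin{lemma}\label{lem:comm}
Let $k\ge2$, and let $a=\sum a_i\,\ud x^i$, where the $a_i$ are anti-Hermitian $m\times m$ matrices. Then
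\[
|\tr a^{\wedge(2k-1)}|\lesssim_{m,k}|a\wedge a|^{k-1/2}.
\]
\end{lemma}

\begin{proof}
By homogeneity, it suffices to bound the left side by a constant when $|a\wedge a|\le1$. We use induction on $m$. Adding scalar matrices to the $a_i$ does not change $a\wedge a$. It does not change the left side either, because $\tr a^{\wedge(2k-2)}=0$. So we may assume that the $a_i$ are traceless. This settles the case $m=1$.

Say $a_1$ has the largest norm, $\mu$. We may assume $\mu\ge1$. The spectrum of $a_1$ has a gap of size $\gtrsim\mu$, which splits $\mathbb C^m$ into two invariant subspaces. Write $a=a'+a''$ for the block diagonal and off-diagonal parts. From $|[a_1,a_i]|\lesssim1$ we get $|a''|\lesssim1/\mu$. For $a_t=a'+ta''$ with $0\le t\le1$, the form
\[
a_t\wedge a_t=(a\wedge a)'+t(a\wedge a)''+(t^2-1)\,a''\wedge a''
\]
is bounded. Hence so is
\[
\frac{\ud}{\ud t}\tr a_t^{\wedge(2k-1)}=(2k-1)\tr\big(a''\wedge(a_t\wedge a_t)^{\wedge(k-1)}\big).
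\]
At $t=0$, apply the induction hypothesis to the two blocks of $a'$.
\end{proof}

We next describe the building blocks of the examples. Let $\phi:\mathbb S^{m-1}\to\G'$ be smooth, with $\G'$ as in Section~\ref{subsec:red}, and extend it to be $0$-homogeneous. A \emph{bubble} is the connection $-\psi\,\phi_{;x}$ on $\R^m$, where $\psi=0$ near $0$ and $\psi=1$ for $|x|\ge\frac12$. Outside $B_{1/2}$ it is the gauge transform of $0$ by $\phi$.

Given disjoint balls of radius $s$, we use $\phi$ to glue a rescaled bubble in each ball to the trivial connection outside. The resulting bundle over $\R^m$ is trivial. So we obtain a smooth connection, flat outside the balls, with $|F|\lesssim s^{-2}$.

Suppose that $m=2k\le d$ and that $[\phi]$ has infinite order. By (T1), some invariant polynomial of degree $k$ has nonzero integral over the bubble. By Chevalley's theorem \cite[Chapter~VIII, \S8]{Bou}, the invariant polynomials of degree $k$ on $\g'$ are spanned by the functions $\xi\mapsto\tr\varrho(\xi)^k$, where $\varrho$ is a representation. We may thus take the polynomial to be of this form, with $\varrho$ unitary. We extend $\varrho$ by zero on the center.

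A gauge transformation on a ball takes values in one component of $\G$. After multiplying by a constant, we may take this to be the identity component. Then \eqref{eq:trans}, with $A'=0$, gives $\tr\varrho(F)^{\wedge k}=\ud T$, where $T$ is computed from $\tA$. Where $F=0$, the form $T$ is a constant multiple of $\tr\varrho(\tA)^{\wedge(2k-1)}$, and $\tA\wedge\tA=-\ud\tA$. By Lemma~\ref{lem:comm},
\begin{equation}\label{eq:T}
|T|\lesssim\min\big(|\tA|^{2k-1},|\rd\tA|^{k-1/2}\big)\qquad\text{a.e.\ on }\{F=0\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For (1), it suffices to give an example for each term of $\Phi$. The examples in Steps~1 and 2 have $|F|\le cM$ with $c$ small. They therefore satisfy $\nrm{F}_{L^{d/2}}\le M$, and $r_c\ge1/\Lambda$ when $M\le\Lambda^2/C$. They also prove (2).

\step{Step 1: The term $M$} Let $\mu$ be a small multiple of $M^{1/2}$, let $\xi\in\g$ be small and nonzero, and take $A=\mu\sin(\mu x^1)\,\xi\,\ud x^2$. Let $H(x)$ be the holonomy around the square with corner $x$ and sides $e_1/\mu$, $e_2/\mu$. Then $|H(x)-Id|$ is a continuous, periodic and nonconstant function of $\mu x^1$.

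This quantity is gauge invariant. For almost every $x$ it can be computed from $\tA$, since the gauge transformation is absolutely continuous on almost every such square. Two parallel transports differ by at most a constant times the $L^1$ distance between their coefficients. Integrating over $x\in B_{1/2}$ gives
\[
1\lesssim\mu^{-1}\nrm{\tA}_{L^1},\qquad1\lesssim\mu^{-1}\nrm{\tA(\cdot+ye_1/\mu)-\tA}_{L^1(B_{3/4})}\lesssim\mu^{-2}\nrm{\rd\tA}_{L^1},
\]
for a suitable fixed $y$. Thus $\nrm{\tA}_{L^1}\gtrsim M^{1/2}$ and $\nrm{\rd\tA}_{L^1}\gtrsim M$.

If $\g$ has a central element $\xi\ne0$, take instead $A=cMx^1\xi\,\ud x^2$. Then $\ud\langle\xi,\tA\rangle=cM|\xi|^2\,\ud x^1\wedge\ud x^2$. Integrating against a fixed test form gives $\nrm{\tA}_{L^1}\gtrsim M$.

\step{Step 2: The term $M^{4/3}$} Let $d\ge4$ and $\g'\ne0$, and choose $[\phi]\in\pi_3(\G')$ of infinite order. Place $\nu\simeq M^2$ bubbles of radius $s\simeq M^{-1/2}$ in the ball of radius $\frac14$ in $\R^4$. Pull this connection back to $\R^d=\R^4\times\R^{d-4}$.

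Integrate $\tr\varrho(F)^{\wedge2}=\ud T$ against $\psi_1(x')\psi_2(x'')\,\ud x''$. Here $\psi_1$ and $\psi_2$ are fixed cutoffs supported in balls of radius $\frac12$, with $\psi_1=1$ for $|x'|\le\frac14$ and $\int\psi_2=1$. The connection is flat on the support of $\ud\psi_1$. By \eqref{eq:T},
\[
M^2\lesssim\min\Big(\int_{B_1}|\tA|^3,\ \int_{B_1}|\rd\tA|^{3/2}\Big).
\]
Since $d\ge4$, it follows that $\nrm{\tA}_{L^{d,\infty}}\gtrsim M^{2/3}$ and $\nrm{\rd\tA}_{L^{d/2,\infty}}\gtrsim M^{4/3}$.

\smallskip
In the remaining steps we use $\nu\simeq M^{d/2}$ bubbles in $\R^d$, of radius $s=C_1/\Lambda$. With suitable constants, $\nrm{F}_{L^{d/2}}\le M$ and $r_c\ge1/\Lambda$.

\step{Step 3: The logarithm when $\pi_{d-1}(\G)$ is infinite} Let $d=2k$, and let $[\phi]$ have infinite order. Pack the bubbles in $B_{t_0}$, where $t_0\simeq s\nu^{1/d}\simeq M^{1/2}/\Lambda$. We have $t_0\le\frac14$ if $C$ is large.

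For dyadic $t\in[t_0,\frac12]$, integrate $\tr\varrho(F)^{\wedge k}=\ud T$ against a cutoff which equals $1$ on $B_t$ and is supported in $B_{2t}$. By \eqref{eq:T} and H\"older's inequality,
\[
\nu\lesssim t^{-1}\int_{B_{2t}\setminus B_t}|\rd\tA|^{\frac{d-1}2}\lesssim\Big(\int_{B_{2t}\setminus B_t}|\rd\tA|^{d/2}\Big)^{\frac{d-1}d}.
\]
The number of such $t$ is comparable to $L$. Summing, we get $\nrm{\rd\tA}_{L^{d/2}}\gtrsim M^{d/(d-1)}L^{2/d}$.

\step{Step 4: The logarithm when $\pi_{d-1}(\G)\ne0$} Let $[\phi]\ne0$. Choose the centers $z$ so that the balls $B_\ell(z)\subset B_1$ are disjoint, with $\ell\simeq M^{-1/2}$ and $s\le\ell$.

On $B_\ell(z)$, $\tA$ is the transform of the bubble by some gauge transformation $O$. By the density of smooth $\G$-valued maps \cite[Lemma~3.2]{OT}, $O$ is continuous and nullhomotopic on almost every sphere centered at $z$. On those of radius $t\in(s,\ell)$, the map $O\phi$ is therefore not nullhomotopic, and $|\rd(O\phi)|=|\tA|$. Morrey's inequality on the sphere gives
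\begin{equation}\label{eq:sphere}
t\int_{\rd B_t(z)}|\tA|^d\gtrsim1\qquad\text{for a.e.\ }t\in(s,\ell).
\end{equation}
Using a single bubble and letting $s\to0$, this proves (3).

For (1), note that $\gamma=\frac43$ in the present case. If $\Lambda\le M^2$, then $ML^{2/d}\lesssim M^{4/3}$ and Step~2 suffices. So assume $\Lambda\ge M^2$. By \eqref{eq:sphere} and the Sobolev inequality, for each dyadic $t\in[s,\ell^2]$,
\[
1\lesssim\int_{B_{2t}(z)\setminus B_t(z)}\Big(|\rd\tA|^{d/2}+\frac{|\tA|^{d/2}}{|x-z|^{d/2}}\Big).
\]
The number of such $t$ is $\gtrsim\log(\Lambda/M)\gtrsim L$. Let $\bar A$ be the mean of $\tA$ over $B_\ell(z)$. By Hardy's inequality and H\"older's inequality, respectively,
\[
\int_{B_\ell(z)}\frac{|\tA-\bar A|^{d/2}}{|x-z|^{d/2}}\lesssim\int_{B_\ell(z)}|\rd\tA|^{d/2},\qquad
\int_{B_{2\ell^2}(z)}\frac{|\bar A|^{d/2}}{|x-z|^{d/2}}\lesssim\ell^d|\bar A|^{d/2}\lesssim\int_{B_\ell(z)}|\tA|^{d/2}.
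\]
Summing over $t$ and $z$, we obtain $\nu L\lesssim\nrm{\tA}_{\dot W^{1,d/2}(B_1)}^{d/2}$. Hence $\nrm{\tA}_{\dot W^{1,d/2}(B_1)}\gtrsim ML^{2/d}$.
\end{proof}

\begin{remark}
If $\pi_{d-1}(\G)\ne0$, Theorem~\ref{thm:sub} also fails for $p$ slightly below $d/2$. A single bubble of radius $s$ has $\nrm{F}_{L^p}\simeq s^{d/p-2}$, which tends to $0$ with $s$. On the other hand, the argument for \eqref{eq:sphere} gives $\nrm{\tA}_{L^{p^*}(B_1)}\gtrsim1$ in every gauge whenever $p^*>d-1$.
\end{remark}

\end{document}
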